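\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{a4}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}^1}
\def\OO{\mathcal{O}}
\def\M{\mathcal{M}}
\def\FF{\mathcal{F}}
\def\GG{\mathcal{G}}
\def\SL{\mathrm{SL}_2}
\def\PSL{\mathrm{PSL}_2}
\def\PGL{\mathrm{PGL}_2}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\osc{\operatorname{osc}}
\def\diam{\operatorname{diam}}
\def\N{\mathrm{N}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\fQ{\mathfrak{Q}}
\def\Ent{\mathsf{H}}

\begin{document}

\title[Cycle integrals, class groups and a central limit theorem]{Cycle integrals of modular functions, class groups and a central limit theorem}
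\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the values of a modular function, defined by cycle integrals, are distributed over the classes of a single real quadratic discriminant $t^2-4$. As $t\to\infty$, with no averaging over $t$, they obey a non-degenerate Gaussian law in the plane. For the $j$ function this law is centred at $720$. The result extends to other discriminants of small regulator and to periods of Maass forms. It rests on a mixing theorem of all orders for the closed geodesics of discriminant $D$, with error $\exp(-\kappa\log D/\log\log D)$.
\end{abstract}

\maketitle

\section{Introduction}

By the theory of complex multiplication, the values of Klein's $j$ function at the imaginary quadratic irrationalities of a fixed discriminant form a full set of conjugate algebraic integers, indexed by the class group. A theorem of Duke \cite{Du} describes how they are distributed when the discriminant is large: they follow the image under $j$ of the hyperbolic measure. This paper is about the same question for positive discriminants.

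Let $\Gamma=\SL(\Z)$ and let $D>0$ be a non-square discriminant, not necessarily fundamental. The quadratic irrationalities $w$ of discriminant $D$ fall into $h(D)$ classes under $\Gamma$. Each class gives a closed geodesic $C_w$ of length $L=2\log\varepsilon_D$, where $\varepsilon_D>1$ is the least unit of norm one in the order $\OO$ of discriminant $D$. For a modular function $f$, holomorphic on the upper half plane, one sets
$$
f(w)=\int_{C_w}f(z)\,ds,\qquad f^{nor}(w)=\frac{f(w)}{L}.
$$

These values go back to Duke, Imamo\=glu and T\'oth \cite{DIT} and to Kaneko \cite{Ka}, who asked about the range and the distribution of $j^{nor}(w)$. Bengoechea and Imamo\=glu \cite{BI1} proved convergence and eventual interlacing along the branches of the Markov tree. By \cite{BI2} and \cite{BHI}, the real part always lies in $[706.32\ldots,744]$. Less is known about the distribution. Write $\langle f\rangle$ for the constant term of $fE_2$, so that $\langle j\rangle=720$. Duke, Friedlander and Iwaniec \cite{DFI} and Masri \cite{Mas} showed that the mean of $j^{nor}$ over the classes of a fundamental discriminant tends to $720$. Matsusaka \cite{Mat} showed that $f^{nor}$ concentrates at $\langle f\rangle$ when all closed geodesics are ordered by length.

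Our first theorem gives the limit law inside one class group.

\begin{theorem}\label{main}
Let $f$ be a non-constant modular function. Let $D=t^2-4$ and choose $w$ uniformly among the $h(D)$ classes of discriminant $D$. As $t\to\infty$ through the integers,
$$
\sqrt{L}\,\bigl(f^{nor}(w)-\langle f\rangle\bigr)
$$
converges, in distribution and with all moments, to a centred Gaussian on $\C=\R^2$ whose covariance is positive definite and depends only on $f$. For $f=j$ the real and imaginary parts of the limit are independent.
\end{theorem}

In particular $j(w)$ is real for only $o(h(D))$ classes. The family contains the discriminants $9m^2-4$ of the Markov forms. Thus, while the Markov values have real part below $710$ (cf. \cite{BHI}), a typical value of discriminant $9m^2-4$ lies at distance of order $(\log m)^{-1/2}$ from $720$.

The proof needs small split primes, in the following form.
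\begin{itemize}
\item[$(S_B)$] For every $y$ with $(\log D)^B\le y\le D$ there are at least $\sqrt y$ primes $p\in(y,2y]$ with $\left(\frac Dp\right)=1$.
\end{itemize}
Every large $D$ satisfies $(S_{20})$, by the recent theorem that no Dirichlet $L$-function vanishes in $\Re s>7/8$ \cite{OAI}. This is our only use of that preprint. Without it, classical estimates give Theorem \ref{main}, for any $\epsilon>0$, outside a set containing $O(T^\epsilon)$ integers $t\le T$ (see section \ref{sec-scales}). The next two theorems do not depend on \cite{OAI}.

Let $X=\SL(\R)/\Gamma$ be the space of unimodular lattices in $\R^2$. It is the unit tangent bundle of the modular surface, with geodesic flow $a_u=\mathrm{diag}(e^{u/2},e^{-u/2})$. From now on $m$ denotes the invariant probability measure on $X$, on its powers and on their finite covers. Put $U_\delta=\{b\in\SL(\R):\|b-1\|<\delta\}$, with the operator norm, and for a function $\Phi$ on $X^k$ put
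$$
\osc_\delta\Phi(x)=\sup_{b\in U_\delta^k}|\Phi(bx)-\Phi(x)|.
$$
We call a bounded Borel function $\phi:X\to\R$ \emph{regular} if $\int\osc_\delta\phi\,dm\ll\delta^\beta$ for some $0<\beta\le1$. Let $M(D)$ be the least absolute value of the norm of an element of $\OO$ that is not a rational integer times a unit of norm one.

\begin{theorem}\label{clt}
Fix $B,\eta>0$. Let $D\to\infty$ through discriminants that satisfy $(S_B)$ and
$$
M(D)\ge D^\eta,\qquad \log L=o(\log D/\log\log D).
$$
Let $\phi$ be regular with mean zero, and let $w$ be a uniformly chosen class of discriminant $D$. Then $L^{-1/2}\int_{C_w}\phi$ converges, in distribution and with all moments, to the centred Gaussian of variance
$$
\sigma^2(\phi)=\int_\R\int_X\phi(a_ux)\phi(x)\,dm(x)\,du.
$$
If $\phi$ is continuous at every point of some closed orbit and has non-zero integral over it, then $\sigma^2(\phi)>0$.
\end{theorem}

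Some hypotheses on $D$ are needed, since the class number may be small and a unit of norm $-1$ makes all $j(w)$ real. Theorem \ref{clt} applies to a real Hecke--Maass cusp form, which has a non-zero period by \cite{CN}. Hence for $D=t^2-4$ all but $o(h(D))$ of its periods are non-zero. For these discriminants this answers a question of Michel, who asked for one non-zero period (cf. \cite[Question 1.1]{CN}).

Central limit theorems for closed orbits ordered by length are classical (cf. \cite{La}). The difficulty with one discriminant is that there are only $t^{1+o(1)}$ geodesics, of length about $2\log t$. This is about the number of distinguishable orbit segments of half that length. Equidistribution of the geodesics, even at the finest possible scale, therefore says nothing about the relation between their two halves. We need the joint distribution of any number of points on one geodesic, with an error smaller than every power of $1/L$.

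The union of the closed orbits of discriminant $D$ in $X$ is a compact abelian group $G$, the Arakelov class group (see section \ref{sec-group}). Let $\nu$ be its Haar probability measure. For $s\in G$ let $\Lambda_s$ be the corresponding unimodular lattice, and let $|s|$ be the length of the shortest non-zero vector of $D^{1/4}\Lambda_s$.

\begin{theorem}\label{mixing}
Given $k\ge1$ and $B,\eta>0$, there is $\kappa>0$ with the following property. Let $D$ be large and satisfy $(S_B)$, and let $s_1,\dots,s_k\in G$ satisfy $|s_i/s_j|\ge D^\eta$ for $i\ne j$. Then for every Borel function $\Phi:X^k\to[-1,1]$,
$$
\left|\int_G\Phi(gs_1,\dots,gs_k)\,d\nu(g)-\int\Phi\,dm\right|
\le\int\osc_{D^{-\kappa}}\Phi\,dm+\exp\left(-\frac{\kappa\log D}{\log\log D}\right).
$$
\end{theorem}

For $k=2$ this is a quantitative real quadratic form of the mixing conjecture of Michel and Venkatesh \cite{MV}, for shifts of polynomial size. The earlier work known to us concerns pairs of points of negative discriminant. Ellenberg, Michel and Venkatesh \cite{EMV} treated shifts of norm at most $|D|^{1/2-\epsilon}$. Khayutin \cite{Kh} treated all shifts, without a rate, assuming two fixed split primes and no Siegel zero; he used the joinings theorem of Einsiedler and Lindenstrauss \cite{EL}. Blomer, Brumley and Khayutin \cite{BBK} obtained a logarithmic rate under GRH and, on indefinite quotients, the Ramanujan conjecture (see also \cite{BBR}). A recent preprint of Kim \cite{Ki} proves the conjecture for pairs of CM points by averaging translations at split primes. Theorem \ref{clt} requires both all $k$ and a rate beyond all powers of $\log D$.

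We prove Theorem \ref{mixing} by contradiction. Small split primes amplify a slight bias into a strong concentration at a high congruence level. We rule out such a concentration by letting two split ideals act on each other's level structures. The entropy argument that makes these ideals nearly independent is modelled on the product structure of leafwise measures used in \cite{EL}. The role of measure rigidity is taken by the method of Bourgain and Gamburd \cite{BoG}.

Section 2 contains the preliminaries on cycle integrals and Hecke operators, and section 3 the arithmetic of $G$. In section 4 we prove an expansion property, and in section 5 we deduce Theorem \ref{mixing}. Theorems \ref{clt} and \ref{main} are proved in section 6.

\section{Preliminaries}

\subsection{Cycle integrals}

A modular function $f=\sum c_ne(nz)$, where $e(z)=e^{2\pi iz}$, grows exponentially in the cusp. We replace it by a bounded function with the same cycle integrals. A function of this kind on a suspension space is built in \cite{Mat} from \cite[Lemma 4.1]{BI1}; we need one that is regular on $X$. Write $f^-=\sum_{n<0}c_ne(nz)$.

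\begin{lemma}\label{observable}
There is a function $\phi_f:X\to\C$ with regular real and imaginary parts, continuous at every point of every closed orbit, such that $\int\phi_f\,dm=\langle f\rangle$ and $\int_{C_w}\phi_f=f(w)$ for all $w$.
\end{lemma}

\begin{proof}
Let $v$ be a non-vertical unit tangent vector at $z$, on the geodesic from $x^-$ to $x^+$. On that geodesic $ds=\bigl(\frac1{\zeta-x^-}-\frac1{\zeta-x^+}\bigr)d\zeta$. Put
$$
F(v)=I(z,x^-)-I(z,x^+),\qquad I(z,x)=\int_{z-i\infty}^{z}\frac{f^-(\zeta)}{\zeta-x}\,d\zeta,
$$
and put $F=0$ on vertical vectors. The integrals converge because $f^-$ decays exponentially downwards. The ray always passes between $x^-$ and $x^+$, so by Cauchy's theorem the derivative of $F$ along the flow is $f^-(z)$.

Suppose $2\le\Im z\le3$. In $I(z,x)$ we may turn the ray about $z$ through $\pi/4$, away from $x$. On the new ray $|\zeta-x|\gg1+|x-\Re z|$. Hence $I$, $\partial_zI$ and $(1+|x-\Re z|^2)\partial_xI$ are bounded. So in this region $F$ is bounded, and has bounded derivatives off the vertical vectors.

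Let $\chi$ be a smooth function of $\Im z$, equal to $0$ below $2$ and to $1$ above $3$. Since $F$ is invariant under $z\mapsto z+1$, the product $\chi F$ is a function on $X$ supported in the cusp. With a dot for the derivative along the flow, define
$$
\phi_f=f-\chi f^--\dot\chi F.
$$
This is bounded, with bounded derivatives outside a compact surface of vertical vectors, which gives regularity. Closed orbits avoid that surface, and on them $f-\phi_f$ is the derivative of $\chi F$. Finally, translating $v$ by $x\in\R$ multiplies the part of $F$ coming from $c_n$ by $e(nx)$, so $\dot\chi F$ has mean zero. The mean of $f-\chi f^-$ is the limit of the means of $f$ over truncated fundamental domains, which is $\langle f\rangle$ by \cite[Proposition 3]{KZ}.
\end{proof}

\begin{lemma}\label{nonzero}
If $\Re f(w)=0$ for all real quadratic $w$, then $f$ is constant.
\end{lemma}

\begin{proof}
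Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$ with $c>0$. As $n\to\pm\infty$, the map $z\mapsto\gamma z+n$ has fixed points $w_n=n+a/c+o(1)$ and $\tilde w_n=-d/c+o(1)$, and translation length $2\log|cn|+o(1)$. The integral
$$
I_n=\int_i^{\gamma i+n}f(z)\left(\frac1{z-\tilde w_n}-\frac1{z-w_n}\right)dz
$$
is an integer multiple of $f(w_n)$, so $\Re I_n=0$. The constant $c_0$ contributes $o(1)$ to $I_n-I_{-n}$. For $f-c_0$ we go from $i$ to $\gamma i$, which contributes $o(1)$ as well, and then horizontally. On the horizontal line $f-c_0$ is periodic with mean zero. Shifting the term with $w_n$ by $n$, we obtain
\begin{align*}
\lim_{n\to\infty}(I_n-I_{-n})&=\int_{\gamma i+\R}(f(z)-c_0)\left(\frac1{z+d/c}-\frac1{z-a/c}\right)dz\\
&=2\pi i\bigl(f^-(a/c)-f^-(-d/c)\bigr).
\end{align*}
Thus $\Im f^-(a/c)=\Im f^-(-d/c)$. The pairs $(a/c,-d/c)$ are dense in $(\R/\Z)^2$, by any non-trivial bound for Kloosterman sums. So $\Im f^-$ is constant on $\R$, whence $f^-=0$.
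\end{proof}

\subsection{Split primes and scales}\label{sec-scales}

Let $\chi$ be the character of $\Q(\sqrt D)$ and $0<\delta<1/2$. If $L(s,\chi)\ne0$ for $\Re s>1-\delta$, $|\Im s|\le D$, the explicit formula gives $\sum_{p\le y}\chi(p)\log p\ll y^{1-\delta}\log^2D$ for $y\le2D$. By the prime number theorem, $(S_B)$ then holds for $B>2/\delta$ and large $D$. By \cite{OAI} one can always take $\delta=1/8$. Alternatively, by \cite[Theorem 12.2]{Mo}, if $\delta$ is small in terms of $\epsilon$ then only $O(T^{\epsilon/2})$ primitive characters of conductor at most $T^2$ have a zero with $\Re s>1-\delta$, $|\Im s|\le T^2$. Each field equals $\Q(\sqrt{t^2-4})$ for $O(\log T)$ integers $t\le T$. This proves the two statements on $(S_B)$ in the introduction.

Until the end of section 5, $D$ runs through a sequence tending to infinity and satisfying $(S_B)$, and all objects may depend on $D$. A \emph{scale} is a function $\lambda=o(\log D)$ such that
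$$
\log D+\max_{n\le D^3}\tau(n)+\frac{\sqrt D}{h(D)L}=e^{o(\lambda)},
$$
where $\tau$ is the divisor function. The left side is $D^{o(1)}$ by the divisor bound and Siegel's theorem. So scales exist, and any given function that is $o(\log D)$ is $o(\lambda)$ for some scale $\lambda$. Given a scale, we write
$$
A\lesssim A'\qquad\text{if}\qquad A\le e^{o(\lambda)}A',
$$
uniformly in the variables present. All split primes that we use exceed $(\log D)^B$.

\subsection{Hecke operators}

Let $n\le D$ be squarefree with large prime factors, and let $\M_n$ be the set of integer $2\times2$ matrices of determinant $n$. The image of $\gamma\in\M_n$ modulo $n$ is a point of $\PP(\Z/n)$, and this identifies $\M_n/\Gamma$ with $\PP(\Z/n)$. We call $\gamma$ \emph{balanced} if $\|\gamma\|\lesssim\sqrt n$. A coset $\gamma\Gamma$ or $\Gamma\gamma$ contains $\lesssim1$ balanced matrices.

Let $\FF=\PP(\Z/N)^k$ with $N\ge1$, or let $\FF=\PGL(\F_N)$ with $N$ prime and $k=1$. For $n$ prime to $N$, $\gamma\in\M_n^k$ and $y=(b,d)\in\SL(\R)^k\times\FF$, put $y\cdot\gamma=(b\gamma/\sqrt n,\gamma^{-1}d)$. The cover
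$$
Y(\FF)=(\SL(\R)^k\times\FF)/\Gamma^k
$$
of $X^k$ is connected in the first case. In the second it has at most two components, of equal mass. Let $T_nF(y)$ be the mean of $F(y\cdot\gamma)$ over $\gamma\in(\M_n/\Gamma)^k$. For $k=1$, the norm of $T_p$ on the orthogonal complement of the locally constant functions is at most $2p^{-1/2+7/64}$, for every $N$ (cf. \cite{COU}, \cite{KS}). Taking products and tensor powers, we get for every $k$
\begin{equation}\label{gap}
\|T_n\|\le n^{-1/4}\quad\text{on that complement.}
\end{equation}

\begin{lemma}\label{hecke}
Give $\SL(\R)^k\times\FF$ the product of Haar measure and the uniform probability. If $F,F'\ge0$ are supported where $\|b\|\lesssim1$, then
\begin{equation}\label{hecke1}
n^{-k}\sum_{\gamma\in\M_n^k}\int F(y\cdot\gamma)F'(y)\,dy\lesssim\|F\|_1\|F'\|_1+n^{-1/4}\|F\|_2\|F'\|_2.
\end{equation}
For functions $u,v\ge0$ on $\FF$, with norms taken for the counting measure,
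\begin{equation}\label{hecke2}
n^{-k}\sum_{\gamma\text{ balanced}}\ \sum_{d\in\FF}u(d)v(\gamma d)\lesssim\frac{\|u\|_1\|v\|_1}{|\FF|}+n^{-1/4}\|u\|_2\|v\|_2.
\end{equation}
\end{lemma}

\begin{proof}
Sum $F$ and $F'$ over $\Gamma^k$. A lattice has $\lesssim1$ bases of norm $\lesssim1$, so the $L^2$ norms grow by a factor $\lesssim1$. Unfolding and \eqref{gap} give \eqref{hecke1}. For \eqref{hecke2} take $F'=1_{\|b\|\le2}\,v$ and $F=1_{\|b\|\le R}\,u$ with a suitable $R\lesssim1$.
\end{proof}

\section{Class group}

\subsection{The lattices of discriminant $D$}\label{sec-group}

We view $\R^2$ as a ring, with conjugation $\overline{(x_1,x_2)}=(x_2,x_1)$ and norm $\N x=x_1x_2$, and we embed $\OO$ in it. Let $G\subset X$ be the set of homothety classes of lattices $x\fa$, where $\N x\neq0$ and $\fa$ is an invertible ideal of $\OO$. It is a group under multiplication of lattices, and $\overline{\Lambda}_g=\Lambda_{g^{-1}}$. The flow $a_u$ acts on $G$ as translation by $a_u\OO$. The components of $G$ are the $h(D)$ orbits $C_w$ (cf. \cite{ELMV}). By genus theory the subgroup of squares has index $\lesssim1$. Comparing covolumes gives
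\begin{equation}\label{hom}
\{x\in\R^2:x\Lambda_g\subset\Lambda_{g'}\}=D^{1/4}\Lambda_{g'/g}.
\end{equation}
On each lattice $D^{1/4}\Lambda_s$ the norm is a primitive integral form of discriminant $D$.

Choose measurably a reduced basis $b(g)\in\SL(\R)$ of $\Lambda_g$, so that the shortest vector has length $\asymp\|b(g)\|^{-1}$. Let $c(v)$ be the largest integer whose square divides $\gcd(v,D)$.

\begin{lemma}\label{ideals}
Let $0<|v|\le D^2$. The set of $s\in G$ such that $D^{1/4}\Lambda_s$ contains a vector of norm $v$ and length at most $D$ has measure $\lesssim c(v)/\sqrt D$. Moreover $\nu\{g:\|b(g)\|>R\}\lesssim R^{-2}$.
\end{lemma}

\begin{proof}
If $\xi$ is such a vector, then $D^{1/4}\Lambda_s=\xi\fa^{-1}$ with $\fa$ integral of norm $|v|$. Primitive ideals of norm $a$ correspond to roots of $x^2\equiv D\pmod{4a}$, and the number of these is $\lesssim c(a)$. So there are $\lesssim c(v)$ choices of $\fa$. For each of them, $s$ lies on $O(1)$ orbit segments of length $O(\log D)$, while $G$ has total length $h(D)L\gtrsim\sqrt D$. For the second claim, sum over $0<|v|\ll\sqrt D/R^2$ and use $\sum_{1\le v\le V}c(v)\le\sum_{c^2\mid D}V/c\lesssim V$.
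\end{proof}

By a \emph{split ideal} we mean a product $\fn$ of prime ideals over distinct split primes. If $n$ is its norm, then $\fn\Lambda_g=\sqrt n\,\Lambda_{g\fn}$ has index $n$ in $\Lambda_g$. Hence
$$
\gamma(g,\fn):=\sqrt n\,b(g)^{-1}b(g\fn)\in\M_n.
$$
Its image modulo $n$ is the \emph{direction} $d(g,\fn)\in\PP(\Z/n)$. Clearly $\gamma(g\fn,\bar\fn)$ is the adjugate of $\gamma(g,\fn)$. If $\fm$ and $\fn$ have coprime norms, then $\gamma(g,\fm)\gamma(g\fm,\fn)=\gamma(g,\fn)\gamma(g\fn,\fm)$, and therefore
\begin{equation}\label{transport}
d(g,\fn)=\gamma(g,\fm)\,d(g\fm,\fn).
\end{equation}

\subsection{Pairs of lattices}

Let $\fP$ be a split ideal of norm $P$, with $1<P\le\sqrt D$. The first lemma below is a form of Linnik's basic lemma (cf. \cite{ELMV}). The second plays the part of Khayutin's bound for the correlation with a Hecke correspondence \cite{Kh}. As in \cite{Kh}, we split a linear map into a linear and an antilinear part over $\OO$.

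Suppose that $\|b(g)\|,\|b(g')\|\lesssim1$ and
\begin{equation}\label{related}
d(g',\fP)=h\,d(g,\fP),
\end{equation}
where $h$ is an integer matrix with $\|h\|\lesssim1$ and determinant $n$ prime to $P$. Then $\Psi=b(g')h\,b(g)^{-1}$ maps $\Lambda_g$ into $\Lambda_{g'}$ and $\fP\Lambda_g$ into $\fP\Lambda_{g'}$. Let $\OO=\Z[\omega]$ and define $\xi,\zeta\in\R^2$ by $(\omega-\bar\omega)\Psi(x)=\xi x+\zeta\bar x$. Then
$$
\xi x=\Psi(\omega x)-\bar\omega\Psi(x),\qquad\zeta\bar x=\omega\Psi(x)-\Psi(\omega x).
$$
With \eqref{hom} and $\det\Psi=n$ this gives
\begin{equation}\label{pair}
\begin{gathered}
\xi\in D^{1/4}\Lambda_{g'/g},\qquad\zeta\in D^{1/4}\Lambda_{gg'},\qquad|\xi|,|\zeta|\lesssim\sqrt D,\\
\N\zeta=\N\xi+nD,\qquad P\mid\N\zeta.
\end{gathered}
\end{equation}
For the last assertion, note that if $\zeta\ne0$ the integral ideal $\fa=\zeta\overline\Lambda_g\Lambda_{g'}^{-1}$ has norm $|\N\zeta|$ and satisfies $\fa\bar\fP\subset\fP$. So $\fa\subset\fP$.

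\begin{lemma}\label{linnik}
If $\nu(E)\gtrsim1$ and $\|b(g)\|\lesssim1$ on $E$, then $d(g,\fP)$ takes $\gtrsim P$ values on $E$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz it is enough to show that the pairs $(g,g')\in E^2$ satisfying \eqref{related} with $h=1$ have measure $\lesssim1/P$. If $\zeta=0$, then $\Psi$ is multiplication by a vector of $D^{1/4}\Lambda_{g'/g}$ of norm $1$. By Lemma \ref{ideals} these pairs have measure $\lesssim D^{-1/2}$. Otherwise $v=\N\zeta$ is a non-zero multiple of $P$, and $\N\xi=v-D\ne0$. The map $(g,g')\mapsto(g'/g,gg')$ is a homomorphism onto a subgroup of index $\lesssim1$. Since $c(v-D)=c(v)$, Lemma \ref{ideals} bounds the measure of these pairs by
$$
\lesssim\frac1D\sum_{\substack{0<|v|\lesssim D\\P\mid v}}c(v)^2\lesssim\frac1D\sum_{c^2\mid D}c^2\frac{D}{Pc^2}\lesssim\frac1P.
$$
\end{proof}

\begin{lemma}\label{shift}
Fix $h$ as above and $s\in G$ with $|s|\ge D^\eta$. The set of $g$ with $\|b(g)\|,\|b(gs)\|\lesssim1$ and $d(gs,\fP)=h\,d(g,\fP)$ has measure $\lesssim P^{-1/4}$.
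\end{lemma}

\begin{proof}
We use \eqref{pair} with $g'=gs$. Here $\zeta\ne0$, as otherwise $\Psi$ would give a non-zero vector of $D^{1/4}\Lambda_s$ of length $\lesssim1$. Apply Lemma \ref{ideals} to $g^2s$, for each possible $\xi$. The measure in question is
$$
\lesssim D^{-1/2}\sum_{c^2\mid D}c\,R_c,
$$
where $R_c$ counts the $\xi\in D^{1/4}\Lambda_s$ with $|\xi|\lesssim\sqrt D$ for which $\N\xi+nD$ is a non-zero multiple of $Pc^2$. Put $V=\sqrt D/c$. If $R_c\ne0$ then $V^2\gtrsim P$. It remains to show $R_c\lesssim VP^{-1/4}$.

Write the norm form as $ax^2+bxy+a'y^2$ with $a$ prime to $2D$. Then $4a\N\xi=(2ax+by)^2-Dy^2$. So our vectors lie in the sublattice $c\mid2ax+by$, which has index $c$ or $c/2$, and on which $c^2\mid4\N\xi$. A reduced basis $e_1,e_2$ of it satisfies $c\ll|e_1|\le|e_2|$ and $|e_1||e_2|\asymp c\sqrt D$. Thus $\xi=x_1e_1+x_2e_2$ with $|x_i|\le X_i$, where
$$
X_1\lesssim V,\qquad X_2\lesssim\sqrt V,\qquad X_1X_2\lesssim V.
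$$
Fix $x_2$ and a prime $p\mid P$. The form is non-degenerate modulo $p$ and $p\nmid nD$, so the polynomial $\N(x_1e_1+x_2e_2)+nD$ in $x_1$ is not identically zero modulo $p$. It therefore has $\lesssim1$ roots modulo $P$, and
$$
R_c\lesssim(1+X_2)(1+X_1/P)\lesssim\sqrt V+V/P\lesssim VP^{-1/4}.
$$
\end{proof}

\section{Expansion property}

In this section and the next, $s_1,\dots,s_k$ are as in Theorem \ref{mixing}. We write $\bm b(g)$, $\bm\gamma(g,\fn)$ and $\bm d(g,\fn)$ for the $k$-tuples formed at the points $gs_1,\dots,gs_k$. They still satisfy \eqref{transport}. We call $g$ \emph{low} if $\|\bm b(g)\|\lesssim1$, and we call $E\subset G$ \emph{large} if $\nu(E)\gtrsim1$. If $g$ and $g\fn$ are low, then $\bm\gamma(g,\fn)$ is balanced, so $\bm d(g,\fn)$ determines it up to $\lesssim1$ choices.

Throughout this section $\fP$ is a split ideal of norm $P\in[e^\lambda,e^{3\lambda}]$, and
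$$
\alpha=(\alpha_1,\dots,\alpha_k)=\bm\gamma(g,\fP).
$$
We first show that two coordinates of $\alpha$ cannot be linearly related modulo a large prime.

\begin{lemma}\label{nograph}
Let $q>e^{30\lambda}$ be prime, $i\ne j$ and $h_1,h_2\in\mathrm{GL}_2(\F_q)$. There is no large set $E$ on which $g$ and $g\fP$ are low and $\alpha_j\equiv h_1\alpha_ih_2\pmod q$.
\end{lemma}

\begin{proof}
Suppose there is one, and let $A=\alpha_i(E)$. By Lemma \ref{linnik}, $|A|\gtrsim P$.

\medskip
\textbf{Linear forms on $A$.} For every real linear form $\ell$ of norm one on matrices,
\begin{equation}\label{spread}
\max_{\gamma\in A}|\ell(\gamma)|\gtrsim\sqrt P.
\end{equation}
Indeed, let $\delta$ be the larger of $P^{-1/12}$ and $\max_A|\ell|/\sqrt P$. We may assume $\delta<1$. Apply \eqref{hecke1} with $k=N=1$, with $F'$ the indicator of $U_\delta$ and $F$ that of $U_\delta A/\sqrt P$. The latter set lies in $\{\|b\|\lesssim1,\ |\ell(b)|\lesssim\delta\}$. This has Haar measure $\lesssim\delta$, because the cone joining it to $0$ lies in a slab in $\R^4$. We get $\delta^3\lesssim\delta^4+P^{-1/4}\delta^2$, so $\delta\gtrsim1$.

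\medskip
\textbf{Lifting the relation to $\Q$.} By \eqref{spread}, there are four points of $E$ at which the $\alpha_i$ are linearly independent. Their determinant $\Delta$ satisfies $0<|\Delta|\lesssim P^2$, so it is prime to $q$. Let $\Psi$ be the linear map on $M_2(\Q)$ sending $\alpha_i$ to $\alpha_j$ at these four points. Then $\Delta\Psi$ has integer coefficients of size $\lesssim P^2$, and $\Psi(x)\equiv h_1xh_2\pmod q$. The identities
$$
\Psi(\alpha_i)=\alpha_j\ \text{ on }E,\qquad\Psi(x)\operatorname{adj}(\Psi(1))\Psi(y)=\det(\Psi(1))\Psi(xy)
$$
hold modulo $q$. For matrix units $x,y$, and after clearing denominators, they are congruences between integers of size $\lesssim P^6$. So they hold exactly. Thus $x\mapsto\Psi(x)\Psi(1)^{-1}$ is an automorphism of the algebra $M_2(\Q)$, and hence is inner. We conclude that
\begin{equation}\label{exact}
h\alpha_ih'=n\alpha_j\quad\text{on }E,
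\end{equation}
with primitive integer matrices $h,h'$ and a positive integer $n$ such that $n^2=\det hh'$. Applying \eqref{spread} to the coordinates of $\Psi$ gives $\|h\|\|h'\|/n=\|\Psi\|\lesssim1$.

\medskip
\textbf{Bound for $n$.} Write $P=P'P''$ with $P'=\gcd(P,n)$. For $p\mid P'$, the matrix $\alpha_i$ has rank one modulo $p$, and $h,h'$ are non-zero modulo $p$. So \eqref{exact} forces either the column space or the row space of $\alpha_i$ modulo $p$ to be a prescribed line. Hence, for one of $\lesssim1$ divisors of $P'$ of size at least $\sqrt{P'}$, the column space or the row space is prescribed modulo that divisor. This gives $|A|\lesssim P/\sqrt{P'}$, so $P'\lesssim1$.

Factor $\alpha_i=\gamma\gamma_0$ with $\gamma_0\in\M_{P'}$ in Hermite normal form. Then $\gamma\in\M_{P''}$ is balanced. There are $\lesssim1$ choices of $\gamma_0$, so one of them occurs with $\gtrsim P''$ matrices $\gamma$. Take a primitive vector $x^T$ in the row lattice of $h$ and a primitive vector $y$ in the column lattice of $h'$. Write $\gamma_0y=cy'$ with $y'$ primitive, so that $c\mid P'$. By \eqref{exact}, $x^T\gamma y'\equiv0$ modulo $N=n/\gcd(n,c)$. So all these $\gamma$ send one given point of $\PP(\Z/N)$ to another. Now \eqref{hecke2} gives $1\lesssim1/N+P^{-1/4}$, and therefore $n\lesssim1$.

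\medskip
It follows that $\|h\|\lesssim1$. Let $\fP''$ be the factor of $\fP$ of norm $P''$. Since $h,h'$ are invertible modulo $P''$, \eqref{exact} gives $d(gs_j,\fP'')=h\,d(gs_i,\fP'')$ on $E$. This contradicts Lemma \ref{shift}.
\end{proof}

We recall three facts about finite groups. A \emph{$K$-approximate subgroup} is a symmetric set $H\ni1$ such that $H^2$ is covered by $K$ translates of $H$.
\begin{itemize}
\item[(I)] If $\rho$ is a symmetric probability measure and $\|\rho*\rho\|_2\ge\|\rho\|_2/K$ with $K\ge2$, there is a $K^{O(1)}$-approximate subgroup $H$ with $|H|\le K^{O(1)}\|\rho\|_2^{-2}$ and $\rho(xH)\ge K^{-O(1)}$ for some $x$ (\cite{BoG}, \cite[Lemma 1.4.1]{Tao}).
\item[(II)] For large $q$, a subset of $\PSL(\F_q)$ of density at least $2q^{-1/3}$ has cube equal to the whole group (\cite{Go}, \cite[\S1.3]{Tao}).
\item[(III)] For $q\ge5$, the cube of a non-trivial conjugacy class of $\PSL(\F_q)$ is the whole group \cite[Chapter 4]{AH}.
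\end{itemize}

We say that two functions $F,F'$ on a large set $E$ are \emph{nearly independent} if the pair $(F,F')$ takes each value on a set of measure $\lesssim|F(E)|^{-1}|F'(E)|^{-1}$.

\begin{prop}\label{square}
Let $\fQ$ be a split ideal of norm $Q=q_1q_2$, with primes $q_1,q_2\in(e^{30\lambda},2e^{30\lambda}]$. Let $E$ be a large set on which $g$, $g\fP$, $g\fQ$ and $g\fP\fQ$ are low. Put
$$
\alpha'=\bm\gamma(g\fQ,\fP),\quad d=\bm d(g,\fQ),\quad d'=\bm d(g\fP,\fQ),\quad d''=\bm d(g\fQ,\bar\fQ).
$$
If each of the pairs $(\alpha,d)$, $(\alpha,d')$, $(\alpha',d'')$ is nearly independent on $E$, then $|\alpha(E)|\gtrsim P^k$.
\end{prop}

\begin{proof}
Let $\mu$ be the law of $\alpha$ for $g$ uniform in $E$. Let $\rho_0$ be the law of $\alpha\tilde\alpha^{-1}$, for two independent samples of $\mu$, in
$$
\GG=\PSL(\F_{q_1})^k\times\PSL(\F_{q_2})^k,
$$
and put $\rho_{l+1}=\rho_l*\rho_l$.

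\medskip
\textbf{Bound for $\|\rho_l\|_2$.} We claim that for every $\epsilon>0$ there is a fixed $l$ such that, for large $D$,
\begin{equation}\label{flat}
\|\rho_l\|_2^2\le e^{\epsilon\lambda}/|\GG|.
\end{equation}
Suppose not. The norms decrease with $l$ and lie between $e^{-O(\lambda)}$ and $1$. So along a subsequence there is $l=l(D)$ for which \eqref{flat} fails and $\|\rho_{l+1}\|_2\gtrsim\|\rho_l\|_2$. By (I) there is an $e^{o(\lambda)}$-approximate subgroup $H$ with $|H|\lesssim e^{-\epsilon\lambda}|\GG|$ and $\rho_l(xH)\gtrsim1$. Now $\rho_l$ is the law of a product of independent factors. Fixing all but the last, we find a large set $E_1\subset E$ on which $\alpha$ lies in one right translate of $H$. Fix a value $\tilde\alpha$ taken on $E_1$ and replace $H$ by $H^2$. Then $\alpha\tilde\alpha^{-1}\in H$ on $E_1$. We show that a bounded power of $H$ is $\GG$, which contradicts the bound on $|H|$.

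Let $\pi$ be the projection to one of the $2k$ simple factors, say $S=\PSL(\F_q)$ in coordinate $i$. The matrices $\alpha_i(E_1)$ number $\gtrsim P$ by Lemma \ref{linnik}. Each maps $W=\tilde\alpha_i^{-1}\pi(H)\subset\PGL(\F_q)$ into $\pi(H)^2$, a set of size $\lesssim|W|$. So \eqref{hecke2} gives
$$
|W|\lesssim|W|^2q^{-3}+P^{-1/4}|W|.
$$
Hence $|W|\gtrsim q^3$, and $\pi(H^3)=S$ by (II).

Let $\pi'$ be the projection to another factor $S'$, in coordinate $j$. Some $x\in H^9$ has $\pi(x)=1$ and $\pi'(x)\neq1$. Otherwise $(\pi,\pi')(H^3)$ is the graph of a homomorphism of $S$ onto $S'$. Then the two primes agree, $i\ne j$, and the homomorphism is conjugation by an element of $\PGL(\F_q)$. This gives $\alpha_j\equiv\pm h_1\alpha_ih_2\pmod q$ on $E_1$. One sign occurs on a large set, which contradicts Lemma \ref{nograph}. Conjugating $x$ by $H^3$ and using (III), we see that $H^{45}$ contains elements with trivial $S$-coordinate and arbitrary $S'$-coordinate.

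Fix $S'$ and take an iterated commutator of such elements, one for each $S\ne S'$. As $S'$ has trivial centre, they can be chosen so that the commutator is non-trivial in $S'$. It is trivial in all other factors. By conjugation and (III) again, a bounded power of $H$ contains $S'$. This holds for each $S'$, and \eqref{flat} follows.

\medskip
\textbf{Bound for $|d(E)|$.} Let $Z=d(E)$ and $Z'=d'(E)$, and let $T$ be the operator on $\ell^2(\PP(\Z/Q)^k)$ that averages the action of $\alpha$ over $\mu$. The values of $\alpha$ of probability at least $1/(2|\alpha(E)|)$ have total probability at least $1/2$. On the fibre of such a value, near independence shows that $d$ takes $\gtrsim|Z|$ values and $d'$ takes $\gtrsim|Z'|$ values. Since $d=\alpha d'$ by \eqref{transport},
$$
\langle T1_{Z'},1_Z\rangle\gtrsim\sqrt{|Z||Z'|}.
$$
Hence $\langle TT^*1_Z,1_Z\rangle\gtrsim|Z|$. By Jensen's inequality for the spectral measure, the same holds for every fixed power of $TT^*$. With $l$ as in \eqref{flat}, the operator $(TT^*)^{2^{l+1}}$ is the action of $\rho_{l+1}$, and $\rho_{l+1}\le e^{\epsilon\lambda}/|\GG|$ pointwise. As $\GG$ acts transitively, $|Z|\lesssim e^{\epsilon\lambda}|Z|^2/Q^k$. Since $\epsilon$ is arbitrary, $|d(E)|\gtrsim Q^k$.

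\medskip
\textbf{Bound for $|\alpha(E)|$.} We now exchange the roles of $\fP$ and $\fQ$. Put $\beta=\bm\gamma(g,\fQ)$, $z=\bm d(g,\fP)$ and $z'=\bm d(g\fQ,\fP)$, so that $z=\beta z'$. Let $R$ be the number of values of $(\beta,z,z')$ on $E$. The direction $d''$ determines $\beta$, and hence $d$, up to $\lesssim1$ choices. So $|d''(E)|\gtrsim Q^k$ as well. Up to $\lesssim1$ choices, $(\beta,z)$ determines $(d,\alpha)$ and $(\beta,z')$ determines $(d'',\alpha')$. Near independence and \eqref{hecke2} therefore give
$$
\max(|z(E)|,|z'(E)|)\lesssim\frac R{Q^k}\lesssim\frac{|z(E)||z'(E)|}{P^k}+Q^{-1/4}\sqrt{|z(E)||z'(E)|}.
$$
The last term is negligible. So $|\alpha(E)|\ge|z(E)|\gtrsim P^k$.
\end{proof}

\section{Mixing property}

We first extend Lemma \ref{linnik} from one point to $k$ points, and then deduce Theorem \ref{mixing}. Two elementary remarks on a large set $E$ will be used.

\emph{Recurrence.} Among more than $2/\nu(E)$ translates of $E$, two meet in measure at least $\nu(E)^2/2$, by Cauchy--Schwarz. Let $e^\lambda\le y\le D$. By $(S_B)$ there is then a split ideal $\fa=\fp\bar\fp'$, over two primes in $(y,2y]$ that avoid any $\lesssim1$ given primes, such that $\{g\in E:g\fa\in E\}$ is large.

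\emph{Uniformity.} Call a function $F$ \emph{uniform} on $E$ if it takes each value on a set of measure $\lesssim1/|F(E)|$. A function with at most $D$ values is uniform on some large subset: discard the fibres of measure below $\nu(E)/(2D)$ and sort the others dyadically. If $F$ is uniform on $E$, then it is uniform on every large $E'\subset E$, we have $|F(E')|\gtrsim|F(E)|$, and its Shannon entropy on $E'$ is $\Ent(F)=\log|F(E)|+o(\lambda)$. In particular any fixed number of functions can be made uniform at once.

\begin{theorem}\label{flatness}
Let $\fn$ be a split ideal of norm $N\le e^{3\lambda}$ and let $E$ be a large set of low points. Then $\bm d(g,\fn)$ takes $\gtrsim N^k$ values on $E$.
\end{theorem}

\begin{proof}
Suppose that, along a subsequence, the set $Z$ of values has density at most $e^{-c\lambda}$ in $\PP(\Z/N)^k$, where $0<c\le1/2$ is fixed. We construct a counterexample to Proposition \ref{square} at a larger scale. Fix an integer $J\ge2$ and put $K=J^J$. Constants in $O(\cdot)$ will not depend on $J$, and $D$ is large in terms of $J$.

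\medskip
\textbf{A path in $E$.} Applying recurrence $K$ times with $y=e^\lambda$, we obtain split ideals $\fa_1,\dots,\fa_K$ and a large set $E_1$ such that
$$
g_l:=g\fa_1\cdots\fa_l\in E\qquad(g\in E_1,\ 0\le l\le K).
$$
Their norms $n_l\asymp e^{2\lambda}$ are prime to each other and to $N$. For an interval $I=\{a+1,\dots,b\}$ put $\alpha_I=\bm\gamma(g_a,\fa_{a+1}\cdots\fa_b)$. Shrink $E_1$ so that all $\alpha_I$ are uniform, and let $\mathsf h(I)=\log|\alpha_I(E_1)|$. For adjacent intervals $\alpha_{I\cup I'}=\alpha_I\alpha_{I'}$, so $\mathsf h$ is subadditive.

Let $A_l$ be the $Z\times Z$ matrix whose $(d,d')$ entry counts the balanced $\gamma\in\M_{n_l}^k$ with $d=\gamma d'$. By \eqref{hecke2},
$$
\|A_l\|\lesssim n_l^k(e^{-c\lambda}+n_l^{-1/4})\lesssim e^{(2k-c)\lambda}.
$$
All the $\bm d(g_l,\fn)$ lie in $Z$. So \eqref{transport} gives $|\alpha_I(E_1)|\le\langle A_{a+1}\cdots A_b1_Z,1_Z\rangle$, and
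\begin{equation}\label{deficit}
\mathsf h(I)\le(2k-c)|I|\lambda+O(\lambda).
\end{equation}

\medskip
\textbf{Choice of the scale.} For $1\le j\le J$, cut $\{1,\dots,K\}$ into consecutive intervals of length $J^j$ and add up their values of $\mathsf h$. These sums decrease with $j$ and are $O(K\lambda)$. So two consecutive sums differ by $O(K\lambda/J)$. Hence there are $r=J^j$, with $1\le j<J$, and an interval $I$ made of consecutive intervals $I_1,\dots,I_J$ of length $r$, such that
\begin{equation}\label{stable}
\sum_{i=1}^J\mathsf h(I_i)-\mathsf h(I)=O(\lambda'),\qquad\lambda':=r\lambda.
\end{equation}
Recurrence with $y=e^{30\lambda'}$ gives a split ideal $\fQ$ for which $E_2=\{g\in E_1:g\fQ\in E_1\}$ is large.

\medskip
\textbf{Near independence.} Let $g^{(0)},\dots,g^{(J)}$ be the points of the path at the ends of $I_1,\dots,I_J$. On $E_2$ consider the functions
$$
\alpha^{(i)}=\alpha_{I_i}(g),\quad\alpha'^{(i)}=\alpha_{I_i}(g\fQ),\quad d_i=\bm d(g^{(i)},\fQ),\quad d_i''=\bm d(g^{(i)}\fQ,\bar\fQ).
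$$
Shrink $E_2$ so that these functions and all their pairs are uniform. By \eqref{transport}, $d_{i-1}$ is determined by $d_0$ and $\alpha^{(1)},\dots,\alpha^{(i-1)}$. Also $\Ent(d_0)=O(\lambda')$. The chain rule and \eqref{stable} give
\begin{align*}
\sum_{i=1}^J\Ent(\alpha^{(i)}\mid d_{i-1})&\ge\Ent(\alpha^{(1)},\dots,\alpha^{(J)}\mid d_0)\\
&\ge\Ent(\alpha_I)-\Ent(d_0)\ge\sum_{i=1}^J\Ent(\alpha^{(i)})-O(\lambda').
\end{align*}
So the mutual informations of the pairs $(\alpha^{(i)},d_{i-1})$ add up to $O(\lambda')$. Reading the path backwards gives the same for $(\alpha^{(i)},d_i)$. It also holds for $(\alpha'^{(i)},d''_{i-1})$, because $E_2\fQ$ is a large subset of $E_1$. Hence for some $i$ all three mutual informations are $O(\lambda'/J)$. By uniformity, each of these three pairs $(F,F')$ takes every value on a set of measure at most
$$
e^{O(\lambda'/J)}|F(E_2)|^{-1}|F'(E_2)|^{-1}.
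$$

For each $J$ we now choose one $D$ so large that $K\lambda\le(\log D)/J$ and that all the factors $e^{o(\lambda)}$ above are at most $e^\lambda\le e^{\lambda'/J}$. Along the resulting sequence, with $J\to\infty$, the function $\lambda'$ is a scale. At this scale $E_2$, $\fP=\prod_{l\in I_i}\fa_l$ and $\fQ$ satisfy the hypotheses of Proposition \ref{square}. It gives $\mathsf h(I_i)\ge(2k-o(1))\lambda'$, contradicting \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
We may assume $B\ge2$. Put $\delta=D^{-\kappa}$ and let $\nu_0$ be the law of $\bm u\cdot(gs_1,\dots,gs_k)$, where $g\in G$ and $\bm u\in U_\delta^k$ are independent and uniform. It suffices to prove
\begin{equation}\label{tv}
\nu_0(Z)-m(Z)\le\tfrac12\exp(-\kappa\log D/\log\log D)
\end{equation}
for all Borel sets $Z\subset X^k$. Indeed, the function $\Phi^+(x)=\sup_{b\in U_\delta^k}\Phi(bx)$ satisfies $\Phi(x)\le\Phi^+(\bm ux)$ and $\Phi^+\le\Phi+\osc_\delta\Phi$. Integrating $\Phi^+$ against $\nu_0$ gives one inequality of the theorem, and $-\Phi$ gives the other.

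If no $\kappa$ works, then \eqref{tv} fails along a sequence with $D\to\infty$ and $\kappa\to0$. Choose a scale $\lambda$ with $\kappa\log D=o(\lambda)$, and put
$$
y=(\log D)^B,\qquad\theta=y^{-1/4},\qquad n=\lfloor\lambda/\log y\rfloor.
$$
Then $\delta\gtrsim1$, $\log(1/\theta)=o(n)$, and some set $Z$ has $\nu_0(Z)-m(Z)=2a$ with $a=e^{-o(n)}$.

Choose prime ideals $\fp_1,\dots,\fp_{2n}$ over distinct split primes $p_j\in(y,2y]$. Let $\fn_j=\fp_1\cdots\fp_j$, of norm $N_j\le e^{3\lambda}$. Let $\nu_j$ be the law of $(\bm u\bm b(g),\bm d(g,\fn_j))$ on $Y_j=Y(\PP(\Z/N_j)^k)$. There are two maps $Y_{j+1}\to Y_j$, namely
$$
\pi_0(b,d)=(b,d\bmod N_j),\qquad\pi_1(b,d)=(b,d\bmod N_j)\cdot\gamma,
$$
where $\gamma\in\M_{p_{j+1}}^k$ has image $d$ modulo $p_{j+1}$. Both preserve $m$. Both send $\nu_{j+1}$ to $\nu_j$; for $\pi_1$ this follows from \eqref{transport} and the invariance of $\nu$ under $\fp_{j+1}$. Moreover
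\begin{equation}\label{corr}
\int(F\circ\pi_1)(F'\circ\pi_0)\,dm=\langle T_{p_{j+1}}F,F'\rangle.
\end{equation}

\medskip
\textbf{The first $n$ primes.} Put $F_0=1_Z-m(Z)$ and $F_{j+1}=\frac12(F_j\circ\pi_0+F_j\circ\pi_1)$. Then $|F_j|\le1$, $\int F_j\,dm=0$ and $\int F_j\,d\nu_j=2a$. By \eqref{gap} and \eqref{corr}, $\|F_{j+1}\|_2^2\le\frac23\|F_j\|_2^2$. So the set $Z_n=\{F_n\ge a\}$ satisfies
$$
\nu_n(Z_n)\ge a,\qquad m(Z_n)\le a^{-2}(2/3)^n\le a^2\theta.
$$

\medskip
\textbf{The last $n$ primes.} Given $Z_j$ with $n\le j<2n$, let $Z_{j+1}$ be the intersection of $\pi_0^{-1}Z_j$ and $\pi_1^{-1}Z_j$ if its $\nu_{j+1}$-measure is at least $\nu_j(Z_j)/2$. Otherwise let $Z_{j+1}$ be their union, which then has measure at least $\frac32\nu_j(Z_j)$. After $u$ unions and $i$ intersections,
$$
1\ge\nu_j(Z_j)\ge a(3/2)^u2^{-i},\qquad\text{so}\qquad2^u\le a^{-2}4^i.
$$
A union multiplies $m(Z_j)$ by at most $2$. By \eqref{gap} and \eqref{corr}, an intersection multiplies it by at most $2\theta$, as long as $m(Z_j)\le\theta$. By induction,
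$$
m(Z_j)\le a^2\theta\,2^u(2\theta)^i\le\theta(8\theta)^i.
$$
At the end $u+i=n$. So $2^n\le a^{-2}8^i$ and $i\ge n/4$. Thus
\begin{equation}\label{singular}
m(Z_{2n})\le e^{-\lambda/20},\qquad\nu_{2n}(Z_{2n})\ge a2^{-n}\gtrsim1.
\end{equation}

By the second inequality and Lemma \ref{ideals}, there is a large set $E$ of low points $g$ such that $(\bm u\bm b(g),\bm d(g,\fn_{2n}))\in Z_{2n}$ with probability $\gtrsim1$ in $\bm u$. For each value $d$ of $\bm d(g,\fn_{2n})$ on $E$, the $b$ with $\|b\|\lesssim1$ and $(b,d)\in Z_{2n}$ then have Haar measure $\gtrsim\delta^{3k}\gtrsim1$. By Theorem \ref{flatness} these $d$ have density $\gtrsim1$. Each point of $Y_{2n}$ has $\lesssim1$ representatives with $\|b\|\lesssim1$. Hence $m(Z_{2n})\gtrsim1$, contradicting \eqref{singular}.
\end{proof}

\section{Gaussian property}

We prove Theorem \ref{clt} by the method of cumulants, in the form given by Bj\"orklund and Gorodnik \cite{BjG}. Let $D$ and $\phi$ be as in that theorem. For $u=(u_1,\dots,u_r)$ let $\mathsf K_m(u)$ and $\mathsf K_\nu(u)$ be the joint cumulants of $\phi(a_{u_1}x),\dots,\phi(a_{u_r}x)$ when $x$ has law $m$ and $\nu$ respectively. A joint cumulant is a fixed polynomial in the moments of the subfamilies, and it vanishes if the variables split into two independent families. We view $\mathsf K_\nu$ as a function on $(\R/L\Z)^r$.

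\begin{lemma}\label{cumulants}
For each $r\ge2$ there is $c>0$ such that, with $\mathcal E=\exp(-c\log D/\log\log D)$,
$$
\mathsf K_m(u)\ll e^{-c\diam u},\qquad\mathsf K_\nu(u)\ll e^{-c\diam u}+\mathcal E,
$$
where the diameters are taken in $\R$ and $\R/L\Z$ respectively. If $u\in\R^r$ has diameter at most $c\log D$, then $\mathsf K_\nu(u)=\mathsf K_m(u)+O(\mathcal E)$.
\end{lemma}

\begin{proof}
Given $W_0>\dots>W_r>0$, consider for each $j$ the components of the graph that joins two times at distance less than $W_j$. These $r+1$ partitions refine one another, so two consecutive ones agree. Thus for some $j<r$ the times fall into \emph{clusters} of diameter at most $rW_{j+1}$, at mutual distance at least $W_j$. We choose one base time in each cluster. Since $a_vU_\delta a_{-v}\subset U_{\delta e^{|v|}}$, a product $\Phi$ of at most $r$ functions $\phi\circ a_v$ with $|v|\le V$, in one or several variables, satisfies
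\begin{equation}\label{osc}
\int\osc_\delta\Phi\,dm\ll(\delta e^V)^\beta.
\end{equation}

\medskip
\textbf{Bound for $\mathsf K_m$.} By \cite[Theorem 1.1]{BEG}, the correlation of $k$ smooth compactly supported functions, at times that are pairwise at least $W$ apart, equals the product of their means up to $O(e^{-c'W})$ times a product of Sobolev norms. For bounded functions $\Phi_i$, cut off where the shortest vector is below $\delta$ and smooth over $U_\delta$; the Sobolev norms are then $\delta^{-O(1)}$. So there is $0<\kappa<1$ such that, for $k\le r$ and $\delta=e^{-\kappa W}$, the error is $O(\delta+\sum_i\int\osc_\delta\Phi_i\,dm)$.

Take $W_0=(\diam u)/r$ and $W_{j+1}=\kappa W_j/(2r)$. There are at least two clusters. By \eqref{osc}, every moment that occurs in $\mathsf K_m(u)$ factors over the clusters up to $O(e^{-\beta\kappa W_j/2})$. This proves the first bound.

\medskip
\textbf{Bound for $\mathsf K_\nu$.} Let $s$ be the class of $a_v\OO$, so that $D^{1/4}\Lambda_s=a_v\OO$, and let $0\ne x\in\OO$. If $x$ is an integer times a unit of norm one, then $|a_vx|^2\ge e^{\operatorname{dist}(v,L\Z)}$. Otherwise $|a_vx|^2\ge|\N x|\ge M(D)$. Hence
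\begin{equation}\label{separation}
|s|^2\ge\min\bigl(e^{\operatorname{dist}(v,L\Z)},D^\eta\bigr).
\end{equation}
Put $\eta_0=\eta$. Given $\eta_j$, let $\kappa_j\le\min(1,\eta_j)$ be admissible in Theorem \ref{mixing} for the exponent $\eta_j/2$ and all $k\le r$, and put $\eta_{j+1}=\kappa_j/(4r)$. Form the clusters on $\R/L\Z$ with $W_j=\eta_j\log D$. Their diameters are at most $\frac14\kappa_j\log D<L/3$, so each lifts isometrically to $\R$. By \eqref{separation}, Theorem \ref{mixing} applies to the base times. Together with \eqref{osc}, it shows that every moment that occurs in $\mathsf K_\nu(u)$ is the product over the clusters of the corresponding moments for $m$, up to $O(\mathcal E)$. So $\mathsf K_\nu(u)=O(\mathcal E)$ if there are several clusters, and $\mathsf K_\nu(u)=\mathsf K_m(u)+O(\mathcal E)$ if there is one. The latter is the case when $\diam u<\eta_r\log D$.
\end{proof}

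The positivity of the variance follows from an argument of Liv\v sic type. We give it in full because $\phi$ need not be continuous.

\begin{lemma}\label{livsic}
If $\sigma^2(\phi)=0$ and $\phi$ is continuous at every point of a closed orbit $C$, then $\int_C\phi=0$.
\end{lemma}

\begin{proof}
Let $S_T=\int_0^T\phi\circ a_u\,du$. By Lemma \ref{cumulants}, $\|S_T\|_2^2=T\sigma^2(\phi)+O(1)$ is bounded. A weak limit $\psi\in L^2(m)$ of $-T^{-1}\int_0^TS_v\,dv$ satisfies $S_T=\psi\circ a_T-\psi$ almost everywhere, for each $T$. The function
$$
\Theta(x)=|\psi(x)|+\int_\R(\osc_{e^{-|u|}}\phi)(a_ux)\,du
$$
is integrable. Let $n^+(t)$ and $n^-(t)$ be the upper and lower unipotent matrices.

Suppose that $x$ and $y$ are random points, each with an absolutely continuous law, and that $y=n^\pm(t)x$ for a random $|t|<1$. Then $|\psi(y)|\le\Theta(x)$ almost surely. Indeed, approximating $\psi$ by compactly supported continuous functions shows that $\psi(a_Ty)-\psi(a_Tx)\to0$ in probability as $T\to\mp\infty$, while $|S_T(y)-S_T(x)|$ is bounded by the integral in $\Theta(x)$.

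Let $x_0\in C$ and let $\ell$ be the period. For $v,t,t',t''$ independent and uniform in a small interval around $0$, put
$$
y_n=a_vn^-(t)n^+(t'e^{-n\ell})x_0,\qquad x_n=n^+(t'')y_n\qquad(n\ge1),
$$
and $y_0=a_vn^-(t)n^+(t')x_0$. All these points have absolutely continuous laws, and the densities of $y_0$ and $x_n$ are bounded uniformly in $n$. Moreover $a_{n\ell}y_n$ differs from $y_0$ by a small lower unipotent. Hence
$$
\mathbb E|S_{n\ell}(y_n)|\le\mathbb E\,\Theta(y_0)+\mathbb E\,\Theta(x_n)=O(1).
$$
On the other hand, for $0\le u\le n\ell$ the point $a_uy_n$ is within $O(e^{-u}+e^{u-n\ell})$ of $a_{u+v}x_0$. So $S_{n\ell}(y_n)=n\int_C\phi+o(n)$ uniformly, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
If $g$ has law $\nu$, then $\int_0^L\phi(a_ug)\,du$ is the integral of $\phi$ over a uniformly chosen $C_w$. After division by $\sqrt L$, its $r$-th cumulant is
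$$
L^{-r/2}\int_{(\R/L\Z)^r}\mathsf K_\nu(u)\,du.
$$
By the hypothesis on $L$ we have $L^r\mathcal E\to0$ for every fixed $r$ and $c$. For $r=1$ the cumulant tends to $0$ by Theorem \ref{mixing} with $k=1$. By Lemma \ref{cumulants}, for $r=2$ it tends to $\int_\R\mathsf K_m(u,0)\,du=\sigma^2(\phi)$, and for $r\ge3$ it is $O(L^{1-r/2}+L^{r/2}\mathcal E)=o(1)$. So all moments converge to the Gaussian ones, which implies convergence in distribution. The last assertion is Lemma \ref{livsic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $D=t^2-4$ with $t\ge4$, and put $\varepsilon=(t+\sqrt D)/2$, a unit of norm one. Then $L\le2\log t$. Let $x\in\OO$ not be an integer times a power of $\varepsilon$. Multiplying by such a power, we may assume $\varepsilon^{-1}\le|x_1/x_2|\le\varepsilon$. As $x\notin\Z$,
$$
D\le(x_1-x_2)^2\le|\N x|\,(\varepsilon^{1/2}+\varepsilon^{-1/2})^2=|\N x|\,(t+2).
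$$
So $M(D)\ge t-2$. Condition $(S_{20})$ holds for large $t$ by section \ref{sec-scales}.

Theorem \ref{clt} therefore applies to $\phi=\Re\bigl(\theta(\phi_f-\langle f\rangle)\bigr)$ for every $\theta\in\C$, where $\phi_f$ is the function of Lemma \ref{observable}. By the Cram\'er--Wold theorem and polarization, $\sqrt L(f^{nor}(w)-\langle f\rangle)$ converges to a centred Gaussian, with all moments. If $\theta\ne0$, Lemma \ref{nonzero} applied to $\theta(f-\langle f\rangle)$ gives a closed orbit on which $\phi$ has non-zero integral. So $\sigma^2(\phi)>0$, and the covariance is positive definite.

Finally, $w\mapsto-w$ permutes the classes of discriminant $D$, and $j(-w)=\overline{j(w)}$. The limit for $j$ is thus a Gaussian invariant under complex conjugation, so its real and imaginary parts are independent.
\end{proof}

\end{document}
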